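# A growth gap for Nichols algebras over non-abelian groups

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathbb K$ be any field. A *module* is a finite-dimensional Yetter–Drinfeld module over a group $G$. For a module $M$ with Nichols algebra $\mathcal B(M)$, put
$$f_M(n)=\sum_{k\le n}\dim\mathcal B^k(M).$$
Call a tuple $(M_1,\dots,M_\theta)$ of absolutely simple modules *admissible* if $G$ is non-abelian and generated by the supports, and the graph joining $i$ and $j$ when $c^2\ne1$ on $M_i\otimes M_j$ is connected.

**Known results.** Heckenberger and Vendramin proved that, for an admissible tuple with $\theta\ge2$, the following are equivalent:

- the Nichols algebra is finite-dimensional;
- the tuple admits all reflections and has a finite Weyl groupoid;
- the tuple belongs to an explicit list.

See [HV1, Theorem 2.1] for $\theta=2$ and [HV2, Theorem 2.5] for $\theta\ge3$. For each $\theta$ only finitely many dimensions occur. Li [L] treats finite-dimensional Nichols algebras of rank two in twisted Yetter–Drinfeld categories. By [AHV], a Noetherian Nichols algebra of a semisimple module has a finite root system.

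That finite Gelfand–Kirillov dimension forces a finite root system is known for diagonal type in characteristic zero [AAH, AG]. Over non-abelian groups it has, to my knowledge, remained open. In particular, Andruskiewitsch conjectured that racks of type C give infinite GK-dimension [A1], [A2, Conjecture 24]. The difficulty is that an infinite root system of rank two may have only $O(\log n)$ real roots of height at most $n$, which is compatible with polynomial growth.

**Theorem A.** *Let $(V,W)$ be an admissible pair over any field. Either $(V,W)$ is, up to order, in the list of [HV1], so that $\dim\mathcal B(V\oplus W)\le 80621568$, or there is $C>0$ such that*
$$f_{V\oplus W}(n)\ge e^{C\sqrt n}\qquad\text{for all }n\ge1 .$$

**Theorem B.** *For an admissible tuple of any rank $\theta\ge2$, over any field, the Nichols algebra has finite GK-dimension if and only if it is finite-dimensional.*

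**Corollary C.** *Suppose that the support of a module $M$ contains two distinct conjugacy classes $E,F$ of the subgroup $\langle E\cup F\rangle$ that do not commute elementwise. Unless their sizes are $(2,2)$, $(2,3)$ or $(2,4)$ up to order, $f_M(n)\ge e^{C\sqrt n}$ for some $C>0$.*

Type C [ACG] is the case $\min(|E|,|F|)>2$ or $\max(|E|,|F|)>4$. A finite rack with a faithful cocycle is realized as the support of a module, so Corollary C proves Andruskiewitsch's conjecture. I do not claim that the exponent $1/2$ is optimal.

The proof of Theorem A extends the recursion for $(\operatorname{ad}V)^k(W)$ from [HS1, Theorem 1.1] to all primitive degrees, including imaginary ones. It then examines a degree where the resulting module is largest. The Stern–Brocot tree, which indexes these degrees, was used for diagonal type in [H].

**Conventions.** Write $|x|$ for the $G$-degree, $g\triangleright h=ghg^{-1}$, and $c(x\otimes y)=|x|y\otimes x$. The double braiding $c^2$ conjugates a pair of degrees $(g,h)$ by $gh$, so it moves the pair exactly when $gh\ne hg$. If an invertible operator $s$ cyclically permutes $\ell$ summands of a space $E$, then
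$$\operatorname{rank}(1\pm s)\ge(1-1/\ell)\dim E.\tag{1}$$
Call $M$ *slow* if $\liminf n^{-1/2}\log f_M(n)=0$. Since $\dim\mathcal B^k(M)$ is the rank of the quantum symmetrizer, slowness passes to field extensions, subquotients and associated graded modules.

## 2. Factorization by slope

Lemma 1 is a Harder–Narasimhan type argument, modelled on the one for Hall algebras [Re]. The count in (d) follows an idea of Rosso [Ro].

Grade $\mathcal B=\mathcal B(M_1\oplus\dots\oplus M_\theta)$ by $\mathbb N_0^\theta$, with basis $\alpha_i$. Choose a real linear form $\ell$ with $\ell(\alpha_1)<\dots<\ell(\alpha_\theta)$ linearly independent over $\mathbb Q$. Compare nonzero degrees by their slope $\ell/\mathrm{ht}$, where $\mathrm{ht}$ is the sum of the coordinates. Define
$$P_\alpha=\bigcap_{\mu+\nu=\alpha,\ \mu>\nu}\ker\Delta_{\mu,\nu}\subseteq\mathcal B_\alpha,\qquad I_\alpha=\sum_{\mu+\nu=\alpha,\ \mu>\nu}\mathcal B_\mu\mathcal B_\nu .$$

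**Lemma 1.**

(a) *Multiplication $\bigoplus_{\lambda_1>\dots>\lambda_r}P_{\lambda_1}\otimes\dots\otimes P_{\lambda_r}\to\mathcal B$ is bijective.*

(b) *$\mathcal B_\alpha=P_\alpha\oplus I_\alpha$.*

(c) *For a primitive vector $\beta$, $\dim P_\beta$ is the coefficient of $t^\beta$ in the logarithm of the Hilbert series, and $\dim\mathcal B^k(P_\beta)\le\dim\mathcal B_{k\beta}$.*

(d) *If $P_\beta\neq0$ for $N$ primitive vectors of height at most $n$, then $f(nN)\ge2^N$.*

*Proof.* A sequence $\kappa$ of nonzero degrees defines a component $\Delta_\kappa$ of the iterated coproduct, and a path with steps $(\mathrm{ht}\,\kappa_i,\ell(\kappa_i))$. Call it concave if its slopes strictly decrease.

Let $\lambda$ be concave and $x=x_1\cdots x_r$ with $x_i\in P_{\lambda_i}$. A term of $\Delta x$ has left degree $\eta=\sum\mu_i$, where $\lambda_i=\mu_i+\nu_i$ and $\mu_i\le\lambda_i\le\nu_i$, zero vectors being allowed. With $s_j=\lambda_1+\dots+\lambda_j$,
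$$\eta-s_j=\sum_{i>j}\mu_i-\sum_{i\le j}\nu_i .$$
So $\eta$ lies weakly below the line through each edge of $\lambda$, and $\eta=s_j$ forces all terms on the right to vanish. Hence $\Delta_\lambda x=x_1\otimes\dots\otimes x_r$, and $\Delta_\kappa x=0$ unless $\kappa$ lies weakly below $\lambda$. This gives injectivity.

For $0\ne x\in\mathcal B_\alpha$, take a maximal concave $\kappa$ with $\Delta_\kappa x\ne0$. Then $\Delta_\kappa x\in\bigotimes P_{\kappa_i}$. Otherwise a higher refinement of $\kappa$, and hence its concave hull, would have a nonzero component. Subtracting the corresponding product from $x$ and repeating proves (a).

For (b), ordered products with $r\ge2$ lie in $I_\alpha$. Conversely, $\mathcal B_{\kappa_1}\cdots\mathcal B_{\kappa_r}$ lies in the span of ordered products along paths weakly above $\kappa$. To see this, replace $\kappa$ by its concave hull, expand each factor by (a), and use descending induction on paths.

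Part (d) and the first claim of (c) follow from (a). Finally, $\Delta_{\beta,\dots,\beta}$ composed with multiplication is the quantum symmetrizer on $P_\beta^{\otimes k}$, because degrees $\mu_i\le\beta$ add up to a primitive $\beta$ only if all but one vanish. ∎

## 3. Farey systems

In Sections 3 and 4, $V$ and $W$ are arbitrary modules. Let $\Lambda$ be the set of primitive vectors in $\mathbb N_0^2$. An *edge* is a pair $(\beta,\gamma)$ in $\Lambda$ with $\det(\beta,\gamma)=1$. Every element of $\Lambda\setminus\{\alpha_1,\alpha_2\}$ is the sum of a unique edge, whose members are its *parents*.

A *triangle* $T=(A,B;C)$ consists of modules and morphisms $a:A\otimes B\to C$ and $b:C\to A\otimes B$. Put
$$m_T=ba,\qquad l_T=(1\otimes a)(c\otimes1)(1\otimes b),\qquad r_T=(a\otimes1)(1\otimes c)(b\otimes1).$$
These act on $A\otimes B$, $A\otimes C$ and $C\otimes B$ respectively.

A *Farey system* on $(V,W)$ consists of modules $Y_\beta$ for $\beta\in\Lambda$, with $Y_{\alpha_1}=V$ and $Y_{\alpha_2}=W$, and a triangle $T(\beta,\gamma)=(Y_\beta,Y_\gamma;Y_{\beta+\gamma})$ for each edge, such that
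$$m_{T(\beta,\gamma)}=1-c^2+\begin{cases}0&(\beta,\gamma)=(\alpha_1,\alpha_2),\\ l_{T(\beta,\gamma-\beta)}&\gamma-\beta\in\Lambda,\\ r_{T(\beta-\gamma,\gamma)}&\beta-\gamma\in\Lambda.\end{cases}\tag2$$
Define the *minimal system* $X$ recursively: $X_{\beta+\gamma}\subseteq X_\beta\otimes X_\gamma$ is the image of the right side of (2), $a$ is that operator, and $b$ is the inclusion. By [HS1, Theorem 1.1], $X_{\alpha_2+k\alpha_1}\cong(\operatorname{ad}V)^k(W)$.

**Lemma 2.** *For every Farey system $Y$ on $(V,W)$, $X_\beta$ is a subquotient of $Y_\beta$. The modules $P_\beta\subseteq\mathcal B(V\oplus W)$ form a Farey system. In particular, if $V\oplus W$ is slow, so is every $X_\beta$.*

*Proof.* Construct submodules $Y^\circ_\beta$ and surjections $p:Y^\circ_\beta\to X_\beta$ compatible with $a$ and $b$, starting from the identity maps of $V$ and $W$. By (2) and induction, $ba$ preserves $Y_\beta^\circ\otimes Y_\gamma^\circ$ and induces the operator defining $X_{\beta+\gamma}$. So we may take $Y^\circ_{\beta+\gamma}=a(Y^\circ_\beta\otimes Y^\circ_\gamma)$ and $p=(p\otimes p)b$.

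Now let $\pi:\mathcal B_\alpha\to P_\alpha$ be the projection along $I_\alpha$. For an edge $(\beta,\gamma)$, $x\in P_\beta$ and $y\in P_\gamma$, put
$$a(x\otimes y)=xy-(|x|y)x,\qquad b=(\pi\otimes\pi)\Delta_{\beta,\gamma}.$$
A nonzero component $\Delta_{\mu,\nu}$ of either product has $\mu\le\gamma$ and $\nu\ge\beta$. As $\beta,\gamma$ is a basis of $\mathbb Z^2$, the inequality $\mu>\nu$ forces $(\mu,\nu)=(\gamma,\beta)$. That component cancels, so $a(x\otimes y)\in P_{\beta+\gamma}$.

No degree of height at most $\mathrm{ht}\,\beta$ has slope in $(\beta,\beta+\gamma]$. Hence $I_\beta\mathcal B_\gamma\subseteq I_{\beta+\gamma}$, and likewise $\mathcal B_\beta I_\gamma\subseteq I_{\beta+\gamma}$. Thus $\pi(uv)=a(\pi u\otimes\pi v)$ for $u\in\mathcal B_\beta$ and $v\in\mathcal B_\gamma$.

In a term of $\Delta_{\beta,\gamma}a(x\otimes y)$, the right factor of $\Delta x$ and the left factor of $\Delta y$ have the same degree $\delta$. It lies in $\mathbb N_0\beta+\mathbb N_0\gamma$ and is coordinatewise at most both $\beta$ and $\gamma$. So $\delta\in\{0,\beta,\gamma\}$.

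The terms with $\delta=0$ give $1-c^2$. The value $\delta=\beta$ occurs only if $\gamma-\beta\in\Lambda$. Then $xy$ contributes $l_{T(\beta,\gamma-\beta)}$, and the other product contributes zero because $\mathcal B_{\gamma-\beta}\mathcal B_\beta\subseteq I_\gamma$. Symmetrically, $\delta=\gamma$ contributes $r_{T(\beta-\gamma,\gamma)}$. This proves (2). The last claim follows from Lemma 1(c). ∎

Triangles can be rotated. Let $T=(A,B;C)$, let $u_i$ be a homogeneous basis of $A$ with dual basis $\xi_i$, and write $b(z)=\sum z_A\otimes z_B$. Define $T'=(C,A^*;B)$ by
$$a'(z\otimes\xi)=\sum\xi(|z_B|^{-1}z_A)\,z_B,\qquad b'(y)=\sum_i|u_i|^{-1}a(u_i\otimes y)\otimes\xi_i .$$
These are morphisms, and both are nonzero if $a$ and $b$ are.

**Lemma 3.** *We have $l_{T'}=r_T$. If $S=(A,C;E)$ is a triangle with $m_S=1-c^2+l_T$, then $m_{T'}=1-c^2+r_{S'}=1-c^2+l_{S''}$.*

*Proof.* Summing over $i$ and using $|z|=|z_A||z_B|$ gives
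$$l_{T'}(z\otimes y)=\sum|z_B|\,a(|z_B|^{-1}z_A\otimes y)\otimes z_B=r_T(z\otimes y).$$
With $c^{-1}(x\otimes z)=z\otimes|z|^{-1}x$, define a linear map $F:\operatorname{End}(A\otimes C)\to\operatorname{End}(C\otimes A^*)$ by
$$F(\varphi)(z\otimes\xi)=\sum_i|u_i|^{-1}\big((1\otimes\xi)c^{-1}\varphi(u_i\otimes z)\big)\otimes\xi_i .$$
Substitution gives $F(1)=c^2$ and $F(c^2)=1$. Since
$$c^{-1}l_T(u_i\otimes z)=\sum a(u_i\otimes z_B)\otimes|z_B|^{-1}z_A,$$
we have $F(l_T)=m_{T'}$. Both $F(m_S)$ and $r_{S'}$ send $z\otimes\xi$ to $\sum_i|u_i|^{-1}a_S'(a_S(u_i\otimes z)\otimes\xi)\otimes\xi_i$. Now apply $F$ to the hypothesis. ∎

Put $R=\{\beta\in\Lambda:X_\beta\ne0\}$. Its elements are called *vertices*, and two vertices forming an edge are *neighbours*. Parents of vertices are vertices.

**Lemma 4.** *If $V,W$ are simple and $R$ is finite for both $(V,W)$ and $(W,V)$, then $(V,W)$ admits all reflections and has a finite Weyl groupoid.*

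*Proof.* Put $\gamma_k=\alpha_2+k\alpha_1$, and let $m$ be maximal with $\gamma_m\in R$. Up to order, the first reflection of $(V,W)$ is $(X_{\gamma_m},V^*)$, with simple roots $\gamma_m$ and $-\alpha_1$.

Build a Farey system on this pair as follows. Keep the modules and triangles between $\gamma_m$ and $\alpha_2$. Put zero strictly between $\alpha_2$ and $-\alpha_1$. On the edge $(\gamma_{k+1},-\alpha_1)$ use $T(\alpha_1,\gamma_k)'$. The first claim of Lemma 3 gives (2) on the edges $(\gamma_{k+1},\gamma_k)$, and the second gives it on the edges $(\gamma_k,-\alpha_1)$. The other relations are unchanged or trivial.

By Lemma 2, the vertices of the reflected pair lie in $\pm R$. Iterating, all alternating reflections beginning with the first exist, and their simple roots lie in $\pm R$. The same argument applies to $(W,V)$. So there are finitely many real roots, which is equivalent to finiteness of the Weyl groupoid [HS2, Chapters 9 and 14]. ∎

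The set $R$ is unchanged by field extension. **In Sections 4–6, $\mathbb K$ is algebraically closed.**

## 4. Strings

A *$U$-string* is a sequence of modules $(S_k)_{k\in\mathbb Z}$ with triangles $T_k=(U,S_k;S_{k+1})$ satisfying $m_{T_k}=1-c^2+l_{T_{k-1}}$. Write $xy=a(x\otimes y)$ and $\partial_\xi=(\xi\otimes1)b$. For $x\in U_g$ and $y$ of degree $h$, the relation reads
$$\partial_\xi(xy)=\xi(x)\,y-\xi((g\triangleright h)x)\,gy+x\,\partial_{g^{-1}\xi}(y).\tag3$$
A $U$-string is also a string for each direct summand of $U$.

Put $X_{-\delta}=X_\delta^*$, and $X_\delta=0$ outside $\pm\Lambda$. For a vertex $\beta$ and $\det(\beta,\gamma)=1$, the modules $X_{\gamma+k\beta}$ form an $X_\beta$-string, the *string at $\beta$*. Indeed, if $\beta$ has parents $(\delta,\gamma)$, then (2) and Lemma 3 show that we may use
$$\dots,\ T(\delta+\beta,\beta)'',\ T(\delta,\beta)'',\ T(\delta,\gamma)',\ T(\beta,\gamma),\ T(\beta,\gamma+\beta),\ \dots$$
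For $\beta=\alpha_1$ or $\alpha_2$, use only the right or left half respectively, extended by zero. The nonzero terms correspond to the neighbours of $\beta$. They form an interval, and $a,b\ne0$ between consecutive nonzero terms.

If $a,b\ne0$ between two consecutive simple terms, these terms belong to the same composition factor of the string. In particular:

$(*)$ *If all nonzero $X_\beta$ are simple, then the string at every vertex is simple.*

On $U\otimes U\otimes S_k$ put $\sigma=c\otimes1$ and $\tau=1\otimes c^2$.

**Lemma 5.** *Let $L=(L_0,\dots,L_m)$ be a finite simple $U$-string with $L_0,L_m\neq0$. Then $L_0$ and $L_m$ are simple, $\ker(1+c)\subseteq U\otimes U$ acts as zero on $L$, and*
$$L_1\cong(1-c^2)(U\otimes L_0),\qquad L_2\cong(1-\tau)(1-\sigma\tau)(1+\sigma)(U\otimes U\otimes L_0).$$

*Proof.* By (3), a submodule killed by $b$ generates a substring under $a$. Likewise, a submodule of $L_m$ generates a substring under the $\partial_\xi$. Hence the ends are simple and, for $k\ge0$, the map $a$ onto $L_{k+1}$ is surjective and $b$ is injective on $L_{k+1}$. Using the string relation twice gives, with $a_2=a(1\otimes a)$,
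$$ba_2=(1\otimes a)(1-\sigma\tau)(1+\sigma)+(1\otimes a_2)(c_{U\otimes U,U}\otimes1)(1\otimes1\otimes b).$$
This yields the formula for $L_2$ and, by induction on $k$, that $a_2$ kills $\ker(1+c)\otimes L_k$. ∎

Put $e(P)=\dim\mathcal B^2(P)=\operatorname{rank}(1+c)$.

**Lemma 6.** *Let $P$ be a $\mu$-dimensional graded subspace of a module, stable under its own support. Then $e(P)\ge\binom\mu2$, strictly if the support is not commutative. If $P$ has a single degree $g$ and $g|_P\ne-1$, then $e(P)\ge\binom{\mu+1}2$.*

*Proof.* For a single degree, $\ker(1+c)$ consists of the matrices $A$ with $A-A^t=-(1+g)A^t$. Let $k=\dim\ker(1+g)$. On this space, the map $A\mapsto A-A^t$ has kernel of dimension $\binom{k+1}2$ and image of dimension at most $\binom{\mu-k}2$. The sum is $\binom{\mu+1}2$ for $k=\mu$, and at most $\binom\mu2$ otherwise.

In general, apply (1) to the orbits of pairs of distinct degrees. These have length at least 2, and at least 3 for noncommuting pairs. ∎

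**Lemma 7.** *Let $V\oplus W$ be slow. Then every vertex has finitely many neighbours. Suppose that $g\in\operatorname{supp}X_\beta$ does not commute with some $h\in\operatorname{supp}X_\gamma$, where $\gamma$ is a neighbour of $\beta$. Put $P=(X_\beta)_g$. Then:*

(a) *for some such $\gamma$ and $h$, $\dim(X_\gamma)_h\ge e(P)$;*

(b) *$\dim P\le3$.*

*Proof.* An infinite string gives $f(CN^2)\ge2^N$ for all $N$, by Lemmas 1(d) and 2. This contradicts slowness.

Index the string at $\beta$ so that $(S_0)_h\ne0$, inverting $h$ if necessary. On $\bigoplus_j(S_j)_{g^jh}$, for $x\in P$ and $\xi\in P^*$, relation (3) becomes
$$\partial_\xi x=\xi(x)+x\partial_{g^{-1}\xi}.$$
A graded composition factor for these operators is generated by a vector $y$ killed by all $\partial_\xi$. For $u\in P^{\otimes j}$, the $j$-fold derivatives of $uy$ are the coordinates of the quantum symmetrization of $u$. So each composition factor is a shifted copy of $\mathcal B(P)$. This proves (a), and shows that $\dim\mathcal B(P)<\infty$.

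Suppose $\mu=\dim P\ge4$. Iterating (a) and Lemma 6, we may assume $\mu\ge32$. Choose a complete $g$-stable flag $(P_i)$ in $P$. A connected braided Hopf algebra is free over its Hopf subalgebras [AAGMV, Proposition 3.6]. So the Hilbert series of $\mathcal B(P)$ is the product of those of the $\mu$ cyclic modules $\mathcal B(P_i)/\mathcal B(P_i)P_{i-1}$. Each of these is nonzero exactly in an interval of degrees $[0,m_i]$ with $m_i\ge1$.

If $\mathcal B^j(P)\ne0$, write $j=\sum j_i$ with $0\le j_i\le m_i$. At least half of the $j_i$ can be raised by one, or at least half can be lowered by one. Hence one of $\mathcal B^{j\pm2}(P)$ has dimension at least $\binom{\lceil\mu/2\rceil}2\ge\mu^2/16$. Therefore so does one of $(S_{\pm2})_{g^{\pm2}h}$.

Repeat with this component and its neighbour $\beta$. Each step at most triples the larger of the two heights, and at least squares $\mu/16$. Thus $f(C3^k)\ge2^{2^k}$ for all $k$. Since $\log2/\log3>1/2$, this contradicts slowness. ∎

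## 5. A maximum principle determines the group

In Sections 5 and 6, $(V,W)$ is admissible and $V\oplus W$ is slow.

The centre of $G$ has finite index, so $G'$ is finite by Schur's theorem. Each $\operatorname{supp}X_\beta$ lies in one coset of $G'$. Elements $g,h$ in the supports of two neighbours generate $G/G'$.

If $G$ has a non-abelian simple quotient, let $\bar G$ be one. Otherwise $G$ has no nontrivial perfect quotient, so *the classes of such $g$ and $h$ generate $G$*. In that case let $\bar G$ be any non-abelian quotient all of whose proper quotients are abelian. In both cases every nontrivial normal subgroup of $\bar G$ contains $\bar G'$.

$(**)$ *If $\bar g$ and $\bar h$ are noncentral, their classes do not commute elementwise.*

This is clear for simple $\bar G$. Otherwise, commuting classes would generate commuting normal subgroups with product $\bar G$, both containing $\bar G'$. Then $\bar G'$ would be central. So $\bar g$ would commute with both classes and would be central.

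Let $d(Y)$ be the dimension of the part of $Y$ whose degrees are noncentral in $\bar G$. For $\beta\neq\alpha_1,\alpha_2$, such a degree of $X_\beta$ is a product of degrees of the parents, one of which is noncentral. So $d(X_\beta)\le3|G'|$ by $(**)$ and Lemma 7(b).

Let $D=\max_\beta d(X_\beta)>0$. Take any vertex attaining $D$, and let $U$ be the noncentral part of its module. Regard its string as a $U$-string. Take any composition factor $L=(L_0,\dots,L_m)$ having a noncentral degree. One exists, because the string has two consecutive nonzero terms, and every degree of $U$ is a quotient of degrees of the parents; at $\alpha_1$ or $\alpha_2$, use the other simple module or $X_{\alpha_1+\alpha_2}$. We have $d(L_k)\le D=\dim U$ for all $k$.

### Case A: $\operatorname{supp}L_0$ has noncentral image $E$ in $\bar G$

By $(**)$, every degree of $U$ moves at least two points of $E$. Apply (1) to $c^2$ on the noncommuting pairs of $\bar G$-degrees in $U\otimes L_0$. This gives $d(L_1)\ge D$, so equality holds throughout. Thus every degree of $U$ moves exactly two points of $E$, the $\bar G$-components of $L_0$ are lines, and $c^4=1$ on the noncommuting part.

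Let $\bar g$ interchange $\bar h$ and $\bar h'$. Since $(\bar g\bar h)^2$ fixes $\bar h$, the element $\bar h$ fixes $\bar h'$. Hence $\bar h$ and $\bar h'=\bar g\triangleright\bar h$ act identically on $E$. The kernel of the action on $E$ is nontrivial, so it contains $\bar G'$. A transitive abelian action is regular, so $|E|=2$. In particular, $\bar G$ is not simple.

Therefore $\dim L_0=2$, $\operatorname{supp}L_0=\{h,h'\}$, $\dim L_1=D$, and $\tau^2=1$. Put $\epsilon=h'h^{-1}$. It commutes with $h$, and for $g\in\operatorname{supp}U$,
$$g\triangleright\epsilon=\epsilon^{-1},\qquad h\triangleright g=\epsilon^{-1}g .$$
All subgroups of $\langle\epsilon\rangle$ are normal, so $\bar G'=\langle\bar\epsilon\rangle$ has prime order $p$.

Fix $g$, and let $U_i$, for $i\in\mathbb Z/p$, be the part of $U$ over $\bar\epsilon^{\,i}\bar g$. These parts are conjugate, of dimension $\mu=D/p$. Put $\sigma'=\tau\sigma\tau$. The braid relation gives $\sigma\sigma'=\sigma'\sigma$, and Lemma 5 gives
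$$L_2\cong\operatorname{im}\,(1-\tau)(1+\sigma')(1+\sigma).\tag4$$
For $0\ne w\in(L_0)_h$ let $E_r=\bigoplus_{i-j=r}U_i\otimes U_j\otimes w$. On $E_r$, the map $1-\tau$ is injective, $\sigma$ shifts both indices by $r$, and $\sigma'$ shifts both by $r-1$. The degree $\bar\epsilon^{\,r}\bar g^2\bar h$ of $E_r$ is conjugate to that of $E_{1-r}$, so it is noncentral unless $2r=1$.

By (1), the operator in (4) has rank at least $(p-1)e(U_0)$ on $E_0$, and at least $(p-2)\mu^2$ on $E_r$ for $r\ne0,1$. Hence
$$p\mu\ \ge\ d(L_2)\ \ge\ 2(p-1)e(U_0)+(p-2)(p-3)\mu^2 .\tag5$$
So $p\le3$ and $e(U_0)\le\mu$. By Lemma 6, $\mu\le3$. Also $\operatorname{supp}U_0$ is commutative, since otherwise $\mu\geq3$ and $e(U_0)>\mu$.

Now $\operatorname{supp}U=\langle\epsilon\rangle\operatorname{supp}U_0$ and $h$ generate $G$. Hence $G'=\langle\epsilon\rangle$ and $G=\langle g,h\rangle$. As $g$ commutes with $\epsilon^pg$, we have $\epsilon^{2p}=1$.

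For $p=2$ this gives $|G'|\in\{2,4\}$. For $p=3$ it gives $|G'|\in\{3,6\}$. If $|G'|=3$, then $g^2$ and $\epsilon^2h$ are central, so $G/Z(G)\cong S_3$.

### Case B: $\operatorname{supp}L_0$ maps to a central element $z\in\bar G$

Then $L_1\ne0$, and all its degrees are noncentral. Grade $U\otimes L_1$ by pairs $(g,h)\in\bar G^2$, with components $U_g\otimes(L_1)_{hz}$. In $m_{T_1}=1+l_{T_0}-c^2$, the second term acts on pairs by $(g,h)\mapsto(g\triangleright h,g)$. The third is invertible and acts by the square of this map.

A noncommuting pair has an orbit of length $\ell\ge3$. Deleting two consecutive components of the orbit leaves a unitriangular block. So the rank on this orbit is at least a fraction $1-2/\ell\ge1/3$ of its dimension.

As $d(L_2)\le D$, there is a degree $g$ of $U$ for which the part of $L_1$ with degrees not commuting with $g$ has dimension at most 3. By $(**)$, $L_1$ lies over a single class $E$, its $\bar G$-components are lines, and $g$ acts on $E$ as a transposition or a 3-cycle.

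The action on $E$ is faithful. This is clear for simple $\bar G$. Otherwise an unfaithful action would be abelian and regular, so $E$ would be commutative and $\bar G=\langle E,z\rangle$ abelian.

Hence $z=1$ and the class of $g$ generates $\bar G$. A transitive group generated by transpositions or by 3-cycles is the full symmetric or alternating group. Here a point stabilizer is a centralizer, so it has nontrivial centre. Thus $\bar G$ is $S_3$ or $A_4$.

Return to $G$, and let $N=\ker(G\to\bar G)$. It contains $\operatorname{supp}L_0$. It centralizes $\operatorname{supp}L_1$, which maps bijectively to $E$. If $g\in\operatorname{supp}U$ and $y\in\operatorname{supp}L_0$ did not commute, then $gy\in\operatorname{supp}L_1$ by Lemma 5. But then $y$ would commute with $gy$, a contradiction.

Choose $gy\in\operatorname{supp}L_1$. Every element of $\operatorname{supp}L_0$ commutes with $g$ and $gy$, hence with $y$. Since the supports of $L_0$ and $L_1$ generate $G$, first $y$ and then all of $N$ is central. So $G/Z(G)=\bar G$.

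### Conclusion

The value $|G'|=6$ cannot occur in Case A. Otherwise we could choose $\bar G$ as a quotient of $G/\langle\epsilon^2\rangle$, and the analysis would give $|G'|\in\{2,4\}$. So we have proved:

**Proposition 8.** *Either Case A holds with $p=2$ and $|G'|\in\{2,4\}$, or $G/Z(G)$ is $S_3$ or $A_4$.*

## 6. Finiteness of $R$

The graph on $R$ is built by successively gluing triangles along edges. So a set of vertices meeting every edge induces a connected graph. If such a set is finite, then $R$ is finite by Lemma 7.

In 6.1 and 6.2 we have $|\bar G'|=2$. The commutator of degrees of $X_\beta$ and $X_\gamma$ is then $\bar\epsilon^{\,\det(\beta,\gamma)}$. So all degrees are noncentral, $d=\dim$, and only Case A occurs.

### 6.1. The case $|G'|=2$

Here $G/Z(G)\cong(\mathbb Z/2)^2$, and simple subquotients of the $X_\beta$ have dimension 2. The centre acts on each $X_\beta$ by scalars, since it does so on $V$ and $W$. At a maximal vertex, $U=U_g\oplus U_{\epsilon g}$. If $g$ acts on $U_g$ by a scalar $q$, then $\sigma^2=q^2$.

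Suppose $q=-1$. By Lemma 5, the operators from $U_g$ square to zero and commute up to sign with those from $U_{\epsilon g}$. Also $L_1=U_gL_0$, because $1-c^2$ is injective on the $D$-dimensional space $U_g\otimes L_0$. Thus $L_k=U_g^kL_0$ and
$$\dim L_k\le2\binom\mu k.\tag6$$

Assume $\mu\ge2$. Lemma 6 forces $g=-1$ on $U_g$. By (5), (6) and simplicity of the ends, every composition factor has dimensions $(2,4,2)$ if $\mu=2$, and $(2,6,6,2)$ if $\mu=3$.

Take a maximal vertex of least height. It is not $\alpha_1$ or $\alpha_2$, and its parents give consecutive terms $S_{-1},S_0$ of dimension less than $D$. A factor meeting $S_{-1}$ must end there and fill $S_{-2}$. So there is only one such factor, and $S_{-1}$ is simple. Likewise $S_0$ is simple and begins a factor. This contradicts $a,b\ne0$ between them.

Hence $D=2$, every vertex is maximal, and all strings are simple by $(*)$. The twist $x\mapsto|x|x$ acts at each vertex by a scalar $q$. If $q=-1$, the vertex has exactly two neighbours by (6).

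Suppose $q\ne-1$. Then $L_2\ne0$ by (5). Since $\dim L_2\le2$, the operator $1+\sigma'$ is singular on $E_0$. As $\sigma'^2=q^2$, we get $q=1$.

Let $q_k$ be the twist of $L_k$. The twist of a tensor product is $c^2$ times the product of the twists. Since $c^2=-1$ on $L_1$, we have $q_1=-q_0$. On $U\otimes U\otimes L_0$ the twist is $q_0\sigma\sigma'$, so (4) gives $q_2=q_0$.

The vertex of $L_1$ has at least three neighbours, so $q_1=1$ and $q_0=q_2=-1$. Thus the vertices of $L_0$ and $L_2$ have only two neighbours, and $L_3=0$. The same conclusion holds at the vertex of $L_1$, so $|R|=4$. If all twists are $-1$, then $|R|=3$.

### 6.2. The case $|G'|=4$

Call a vertex *odd* if its degrees invert $\epsilon$, and *even* otherwise. Odd vertices meet every edge, and their supports are classes of size 4. In Case A we have $\operatorname{supp}U_0=\{g,\epsilon^2g\}$, so $\mu$ is even. Hence $\mu=2$ and $D=4$.

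An even vertex has only odd neighbours. It cannot be maximal, since that would require $\dim L_0=2$. So its module has dimension 2. Thus all nonzero $X_\beta$, and all strings, are simple.

At an odd vertex, $e(U_0)\le2$ forces $g=-1$ on $U_g$. So $x^2$ acts as zero for homogeneous $x\in U$. The element $h$ fixes each degree of $L_2$ and permutes $\operatorname{supp}U$ transitively. The components of $L_2$ are lines, so $L_2=xL_1$ for every nonzero homogeneous $x$. Hence $L_3=0$.

Each odd vertex therefore has exactly one odd neighbour. So there are just two odd vertices, and $R$ is finite.

### 6.3. The cases $S_3$ and $A_4$

Take $\bar G=G/Z(G)$, and let $n=3$ or $4$ respectively. Call a vertex *odd* if its degrees lie outside $\bar G'$, and *even* otherwise. Odd vertices meet every edge. Odd elements have abelian centralizers, so simple odd modules have dimension $n$.

**Step 1. Odd $X_\beta$ are simple.** Otherwise two composition factors give a slow module $Y_1\oplus Y_2$. Consider the minimal system of $(Y_1,Y_2)$. Choose degrees $g$ of $Y_1$ and $h$ of $Y_2$ with $\bar g\ne\bar h$. Their $c^2$-orbit has length 3.

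By (1), $\operatorname{im}(1-c^2)$ contains a plane in the span of this orbit. The element $gh$ is not scalar on that plane, because it permutes the three lines of the orbit cyclically. By Lemma 6, the component of degree $gh$ at $\alpha_1+\alpha_2$ has $e\ge3$.

Applying Lemma 7(a) twice gives two neighbours, each with a component of dimension at least 3. One of them is odd, so it has three composition factors $Y_1',Y_2',Y_3'$ with the same support. Their sum is slow. For the pair $(Y'_1\oplus Y'_2,Y'_3)$, the same orbit gives a component of dimension at least 4. This contradicts Lemma 7(b).

**Step 2. Even vertices.** Let $Y$ be the module of an even vertex, and $S_0$ the first nonzero term of its string. Then $1-c^2$ has rank at most $\dim S_1\le n$ on $Y\otimes S_0$. By (1), the noncentral part contributes at least $n\,d(Y)/2$.

So $d(Y)=0$ for $A_4$, and $d(Y)\in\{0,2\}$ for $S_3$. If $d(Y)=2$, then $c^2=1$ on the central part tensored with $S_0$. In that case the degrees of $S_0$ act by scalars on each central homogeneous component of $Y$.

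Thus $D=n$, all odd vertices are maximal, and all components over noncentral elements of $\bar G$ have dimension at most 1. Let $U$ be the module of an odd vertex, with basis $x_g$ indexed by a class of $\bar G$. Let $L$ be a composition factor of its string containing an odd term. Case A can occur only for $S_3$.

**Step 3. For $g\ne h$, the operator $1+c$ is singular on the three-dimensional span of the $c$-orbit of $x_g\otimes x_h$.**

In Case A, (5) gives $e(U_0)=0$. In the basis $v_i=\epsilon^iv$ we then have $c(v_i\otimes v_j)=-v_{2i-j}\otimes v_i$, and the claim follows.

In Case B, $1-\tau$ is a nonzero endomorphism of each $x_g\otimes x_h\otimes L_0$. On two of the three summands of the orbit, $(1-\tau)(1-\sigma\tau)$ has a block triangular submatrix with nonzero diagonal blocks. If $1+c$ were invertible, Lemma 5 would give a component of $L_2$ over $gh$ of dimension at least 2, which is impossible.

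**Step 4. If $k>0$ and $L_k$ has only central degrees, then $L_{k+1}=0$.**

Let $y_g$ span the component of $L_{k-1}$ over $g^{-1}$. Then $x_gy_h=0$ for $g\ne h$, and the vectors $z_g=x_gy_g$ span $L_k$. The kernel vector from Step 3 has three nonzero coefficients. Applying it to $y_h$ gives $x_gz_h=0$ for $g\ne h$.

Now (3), applied to $x_gz_h$ with $\xi$ dual to $x_g$, shows that $z_h$ is a combination of $z_{g\triangleright h}$ and $z_g$. Hence $x_hz_h=0$ as well.

**Step 5. For $S_3$: if $L_{k-1}$ is even with no central part, then $L_{k+1}$ has only central degrees.**

Over a 3-cycle $s$, the space $U\otimes L_k$ consists of three lines, indexed by the pairs $(g,h)$ of transpositions with $gh=s$. A lift of $s$ permutes them transitively. On this space $ba$ factors through at most a line, so either it is zero or all its matrix entries are nonzero. The entry from $(g,h)$ to $(g\triangleright h,g)$ can come only from $l_{T_{k-1}}$, through the central part of $L_{k-1}$. So it vanishes.

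**Step 6. The shape of $L$.** Write $O$ for an odd term, $Z$ for a central term, and $N$ for a two-dimensional noncentral even term. In Case B, $d(L_2)>0$ by the estimate in Section 5.

For $A_4$, Step 4 gives the shape $(Z,O,O,Z)$, where the last term might vanish.

For $S_3$ in Case A, Steps 4 and 5 give $(N,O,Z)$, where again the last term might vanish.

For $S_3$ in Case B, the central part of $L_2$ is spanned by the vectors $x_gy_g$, where $y_g\in L_1$ lies over $g$. The string relation gives $b(x_gy_g)\in\mathbb K\,x_g\otimes y_g$. If these vectors were nonzero, they would be independent, and odd elements would permute their lines nontrivially. This contradicts Step 2. So $L_2$ has type $N$, and the shape is $(Z,O,N,O,Z)$, possibly truncated after $N$.

In every case all nonzero terms are simple, because central terms occur only at the ends.

**Step 7. Finiteness.** An even vertex $\beta\ne\alpha_1,\alpha_2$ has odd parents $(\delta,\gamma)$. In the string at $\delta$, the simple term $X_\gamma$ is followed by $X_\beta$, with $a$ surjective and $b$ injective. So all of $X_\beta$ belongs to the composition factor containing $X_\gamma$, and $X_\beta$ is simple by Step 6. By $(*)$, the whole string at each odd vertex has one of the shapes above.

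For $A_4$, each odd vertex has exactly two odd neighbours, and they are adjacent. So there are three odd vertices.

For $S_3$, each odd vertex has a unique neighbour of type $N$, and this neighbour is adjacent to all its odd neighbours. By connectedness, all odd vertices are neighbours of a single vertex, so there are finitely many.

In both cases $R$ is finite.

**Proof of Theorem A.** If $V\oplus W$ is slow, then $R$ is finite for $(V,W)$ and for $(W,V)$. Lemma 4 and [HV1, Theorem 2.1] put the pair in the list. If $V\oplus W$ is not slow, the stated bound holds. ∎

**Proof of Corollary C.** Extend scalars to an algebraic closure. Over $\langle E\cup F\rangle$, choose simple submodules of the parts of $M$ supported on $E$ and on $F$. They form an admissible pair. The support sizes in [HV1, Table 1] are $(2,2)$, $(3,1)$, $(3,2)$, $(4,1)$ and $(4,2)$, and a class of size one is central. So the pair is not in the list, and Theorem A applies. ∎

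## 7. Proof of Theorem B

By Theorem A we may assume $\theta\ge3$. Let $M$ be admissible, with $\mathcal B(M)$ infinite-dimensional and of finite GK-dimension.

We use two facts from reflection theory [AHS], [HS2, Chapters 13 and 14]. First, the Hilbert series of a reflection $R_iM$ satisfies
$$H_{R_iM}/H_{M_i}=s_i(H_M/H_{M_i}).\tag7$$
Second, if all reflections exist, they form a Cartan graph. In particular, real roots are positive or negative, and each morphism changes the sign of only finitely many.

The diagram stays connected under reflections. Indeed, reflections are involutions, and a reflected module lies in a tensor product of modules, and their duals, from its own component.

**Step 1. Reduction to finitely many objects.** We reduce to positive characteristic, a technique also used in [HMV]. Let $C_\theta$ bound the dimensions in the rank $\theta$ list of [HV2].

The tuple is defined over a finitely generated subring of $\mathbb K$. Absolute simplicity, connectedness, and $\mathcal B^{C_\theta}(M)\ne0$ are ensured by the nonvanishing of finitely many minors. Invert these and reduce modulo a maximal ideal. Ranks of symmetrizers do not increase, so we obtain an admissible tuple over a finite field, with finite GK-dimension and dimension greater than $C_\theta$.

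Divide $G$ by a torsion-free central subgroup of finite index that acts trivially. The tuple remains admissible, and there are now only finitely many simple modules. By [HV2], it suffices to show that this tuple admits all reflections and has finitely many real roots.

By Lemma 7 each reflection exists, and by (7) it again has finite GK-dimension. So all reflections exist. By (7) and Lemma 1(c), $P_\beta\ne0$ for every positive real root. Lemma 1(d) then gives
$$\#\{\text{positive real roots of height}\le n\}=O(\log n).\tag8$$
Suppose that there are infinitely many real roots.

**Step 2. All rank two restrictions are finite.** Suppose that the restriction to $J=\{i,l\}$ at some object is infinite. Let $w_k$ be the alternating product of $k$ reflections in $J$. For $j\notin J$,
$$w_k\alpha_j=\alpha_j+\sum_{t\le k}m_t\beta_t,$$
where the $\beta_t$ are positive roots and $-m_t\le0$ is the Cartan entry $a_{i_tj}$ at step $t$.

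By Lemma 7, $\bigoplus_k(\operatorname{ad}(M_i\oplus M_l))^k(M_j)$ is finite-dimensional. Its Hilbert series is the part of $\log H_{M_i\oplus M_l\oplus M_j}$ linear in $t_j$. By Lemma 1(c), the roots $w_k\alpha_j$ take finitely many values.

So $m_t=0$ for all large $t$ and all $j\notin J$. Since $a_{ij}$ is unchanged by reflection at $i$, the set $J$ is disconnected from its complement at some object. This is a contradiction.

**Step 3. Real roots have infinite stabilizers.** Let $\Gamma\subseteq GL_\theta(\mathbb Z)$ be the automorphism group of the base object. It is finitely generated. For a real root $\alpha$, let $\Omega$ be the set of pairs $(w,i)$, where $w$ is a morphism to the base object and $w\alpha_i=\alpha$. As there are finitely many objects, it suffices to show that $\Omega$ is infinite.

Each pair defines a simplicial cone
$$\{v\in\alpha^\perp:(w\alpha_j)(v)\ge0\text{ for all }j\}.$$
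Consider its facet given by $j\ne i$. By Step 2 we can go halfway round the rank two restriction to $\{i,j\}$. This gives another cone of the family with the same facet, lying on its opposite side.

If $\Omega$ were finite, these cones would therefore cover $\alpha^\perp$. Take $v$ interior to the cone of $(w,i)$, with $-v$ in the cone of $(w',i')$. Then $w'^{-1}w$ changes the sign of all positive real roots but one, which is impossible.

**Step 4. The contradiction.** Elements of $\Gamma$ of word length at most $k$ have entries bounded exponentially in $k$, and their columns are real roots. By (8), $\Gamma$ has polynomial growth, so it is virtually nilpotent by Gromov's theorem.

Also by (8), no root has an infinite orbit of polynomially growing heights. In particular, $\Gamma$ has no nontrivial unipotent element. By the Lie–Kolchin theorem it has a free abelian subgroup $A$ of finite index, and $A\neq1$ by Step 3. Shrink $A$ so that all its eigencharacters on $\mathbb C^\theta$ have torsion-free image.

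For a real root $\beta$, (8) shows that $A/\operatorname{Stab}_A(\beta)$ has rank at most one. Suppose that $\beta$ has a nonzero component in the generalized eigenspace of a character $\chi\ne1$. Then $\operatorname{Stab}_A(\beta)\subseteq\ker\chi$, so $\ker\chi$ is the saturation of $\operatorname{Stab}_A(\beta)$. Thus all nontrivial characters occurring in $\beta$ have the same kernel, which we call the *type* of $\beta$. If none occurs, $A$ acts unipotently on the span of the orbit of $\beta$, and hence fixes $\beta$.

We claim that two roots in a basis $(w\alpha_j)_j$ never have different types. Otherwise choose such a pair at minimal distance $r$ in the diagram, over all $w$, and a shortest path $i_0,\dots,i_r$ between them. Its interior vertices have no type.

Reflect at $i_0$. If $r=1$, the new root at $i_1$ involves characters of two types, which is impossible. If $r>1$, it has the type of the root at $i_0$, while the root at $i_r$ is unchanged. The set $\{i_0,\dots,i_r\}$ stays connected, with $i_0$ adjacent only to $i_1$. So the distance has decreased, a contradiction.

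Hence all simple roots having a type have the same type $K$, and at least one has a type because $A\ne1$. A finite-index subgroup of $K$ fixes every simple root, so $K=1$. That root therefore has finite stabilizer in $\Gamma$, contradicting Step 3. ∎
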